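\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tn}{\vert\hspace{-.3mm}\vert\hspace{-.3mm}\vert}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\sx}{\mathsf x}
\newcommand{\sff}{\mathsf f}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{On spectral synthesis and summation\\ of Fourier series on higher rank lattices}
\author{Claude}
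\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be any lattice, uniform or not, in a connected simple Lie group with finite centre and real rank at least two. We show that some element of $C_r^*(\Gamma)$ lies outside the weak$^*$ closed span of the group elements that occur in its Fourier series. No method can sum this series. Hence, among lattices in simple Lie groups, real rank one is characterized by the Fej\'er property, by the existence of a Fourier summing net, and by Ditkin's condition at infinity. The obstruction comes from the behaviour of spherical functions near the walls of the Weyl chamber.
\end{abstract}

\section{Introduction}

By Fej\'er's theorem, a continuous function on the circle is the uniform limit of the averaged partial sums of its Fourier series. In particular, it is a uniform limit of trigonometric polynomials which involve only the frequencies present in that series. This is the least one can ask of a Fourier expansion: no summation method is prescribed, and the weights may depend on the function.

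Let now $\Gamma$ be a discrete group, with left regular representation $\lambda$, reduced $C^*$-algebra $C_r^*(\Gamma)$ and von Neumann algebra $vN(\Gamma)$. Every $x\in C_r^*(\Gamma)$ has a formal Fourier series $\sum_g\widehat x(g)\lambda(g)$, and two questions arise:

\smallskip
i) Is there a net of functions $\varphi_i$ on $\Gamma$ such that, for every $x$, the series $\sum_g\varphi_i(g)\widehat x(g)\lambda(g)$ converge in norm and their sums tend to $x$?

\smallskip
ii) Does every $x$ at least lie in the closed span of $\{\lambda(g):\widehat x(g)\neq0\}$?

\smallskip
B\'edos and Conti \cite{BC} call a net as in i) a \emph{Fourier summing net}. The group has the \emph{Fej\'er property} if the $\varphi_i$ can be chosen finitely supported, and the \emph{bounded Fej\'er property} if moreover the associated multipliers are uniformly bounded. Building on \cite{ZM,Ha1,Oz}, they constructed summing nets for amenable, Coxeter and hyperbolic groups, also in the presence of a 2-cocycle. They left open whether such nets always exist, and named $SL(3,\Z)$ as a group that might lack the Fej\'er property.

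Question ii) is a form of spectral synthesis for the Fourier algebra $A(\Gamma)$, the predual of $vN(\Gamma)$ under the pairing $\langle\lambda(g),f\rangle=f(g)$. It is closely related to \emph{Ditkin's condition at infinity}, which asks that $f\in\overline{fA(\Gamma)}$ for all $f\in A(\Gamma)$. Whether all groups satisfy this condition is a problem going back to Eymard \cite{Ey}; it is recorded as open in \cite{AEK}.

We answer these questions in the negative for all lattices in simple Lie groups of higher rank.

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in a connected simple Lie group with finite centre and real rank at least two. Then there exist $x\in C_r^*(\Gamma)$ and $f\in A(\Gamma)$ such that
$$\widehat x(g)f(g)=0\quad\text{for all }g\in\Gamma,\qquad\text{and}\qquad\langle x,f\rangle=1.$$
In particular, $\|x-\sum_g\varphi(g)\widehat x(g)\lambda(g)\|\geq\|f\|_{A(\Gamma)}^{-1}$ for every function $\varphi$ for which the series converges in norm.
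\end{theorem}

Together with the work of Cowling and Haagerup \cite{CH}, this gives a dichotomy.

\begin{theorem}\label{dich}
Let $\Gamma$ be a lattice in a connected noncompact simple Lie group $G$ with finite centre. The following are equivalent.
\begin{itemize}
\item[1)] $G$ has real rank one.
\item[2)] $(\Gamma,\sigma)$ has the bounded Fej\'er property for every 2-cocycle $\sigma$.
\item[3)] $\Gamma$ has the Fej\'er property.
\item[4)] $\Gamma$ has a Fourier summing net.
\item[5)] Every $x\in C_r^*(\Gamma)$ lies in the weak$^*$ closed span of $\{\lambda(g):\widehat x(g)\neq0\}$.
\item[6)] $A(\Gamma)$ satisfies Ditkin's condition at infinity.
\end{itemize}
\end{theorem}

The closest earlier results are the following. Haagerup \cite{Ha2} proved that the Fourier algebra of a simple Lie group of higher rank has no approximate unit bounded in multiplier norm. His induction argument passes to lattices only for \emph{completely} bounded multipliers. Lafforgue and de la Salle \cite{LS} and Haagerup and de Laat \cite{HL} showed that these lattices fail the approximation property of Haagerup and Kraus \cite{HK}. This again concerns Fourier series with operator coefficients; see \cite[Section 2]{dlS}. Theorem \ref{main} implies these results on lattices, and shows that $A(\Gamma)$ has no approximate unit at all.

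For scalar coefficients, Liao \cite{Li} excluded bounded families of radial multipliers on certain non-archimedean symplectic lattices. Very recently, de Laat \cite{dL} proved that $C_r^*(SL(3,\Z))$ fails Grothendieck's approximation property, which rules out the bounded Fej\'er property for this group. His theorem treats all finite rank operators but concerns an infinite compact set, whereas ours treats multipliers and concerns a single element. His proof rests on Heisenberg subgroups, which a uniform lattice does not contain. Our proof uses no subgroup of $\Gamma$.

Here is the idea. At large scales, the spherical functions of $G$, divided by Harish-Chandra's function $\Xi$, resemble the normalized characters of a compact Lie group. This forces the radial part of a bounded multiplier to have a very small normal derivative along the walls of the Weyl chamber. Translates of multipliers are multipliers, and translation moves the walls anywhere in the chamber. So all derivatives are small everywhere, and in higher rank they are small enough to be summed along a path to infinity. Moving to infinity in the chamber at finite cost is the strategy of Lafforgue \cite{La2}, but the estimate which makes it possible here is different.

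We prove that estimate in Section 4. In Section 5 we use it to write differences of radial measures as pointwise products of a small element of $C_r^*(\Gamma)$ and a small element of $A(\Gamma)$, up to a small error. In Sections 6 and 7 we make the two factors nearly disjointly supported. This step adapts Malliavin's use of level sets \cite{Mal}, in a two-variable form suggested by the examples of Schwartz, Varopoulos and Arveson \cite{Sch,Va,Ar}. Section 3 shows that nearly disjoint supports suffice. It uses random choice, truncation and iteration in the manner of \cite{LKK,LP}.

\section{Preliminaries}

The letters $c,C$ denote positive constants which may change from line to line. The exponents $p,q$ are positive even integers.

\subsection{On random Fourier series}

We identify $x\in vN(\Gamma)$ with the function $\widehat x$. Thus $xy$ denotes the \emph{pointwise} product, $x*y$ is the operator product, and $x^*(g)=\overline{x(g^{-1})}$. We write $\|x\|$ for the operator norm, $\|x\|_p$ for the norm of $L^p(vN(\Gamma))$ and $\|f\|_A$ for the norm of $A(\Gamma)=L^1(vN(\Gamma))$. H\"older's inequality gives $\|f\|_A\le\|f\|_2$ and
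\begin{equation}\label{holder}
\|x\|_p^p\le\|x\|^{p-2}\|x\|_2^2,\qquad|\langle x,f\rangle|\le\|x\|_p\,\|f\|_A^{1-2/p}\,\|f\|_2^{2/p}.
\end{equation}
For a random function $y$ supported in a fixed finite set, put $\tn y\tn_p=(\E\|y\|_p^p)^{1/p}$.

\begin{lemma}\label{moments}
1) If $\|y(g)\|_{L^p(\Prob)}\le y_0(g)$ for all $g$, then $\tn y\tn_p\le\|y_0\|_p$.

2) Let $s_i$ be independent standard Gaussian variables, or independent random signs, which are independent of the family $(y_i)$. Then
$$\Big(\E\Big\|\sum_is_iy_i\Big\|_p^p\Big)^{1/p}\le\sqrt p\,\Big(\sum_i\tn y_i\tn_p^2\Big)^{1/2}.$$
The same holds for integrals against white noise.
\end{lemma}

\begin{proof}
Expand the trace of the $(p/2)$-th power of $y^**y$ and apply H\"older's inequality to each term. This gives 1). In 2) it bounds the $p$-th moment by $\E(\sum s_i\tn y_i\tn_p)^p$, because the mixed moments of the $s_i$ are nonnegative.
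\end{proof}

\subsection{On spherical functions}

From now on $G$ is as in Theorem \ref{main}, and $K$ is a maximal compact subgroup. Our reference is \cite[Chapters II and IV]{He}. Let $\fa$ be a Cartan subspace, of dimension $r\geq2$, identified with its dual by the Killing form. Let $\fa^+$ be the open chamber, $W$ the Weyl group, and $\rho$ the half sum of the positive roots with multiplicities. Let $\Sigma_0^+$ be the set of positive indivisible roots, and put
$$n=|\Sigma_0^+|,\qquad d=n+\frac r2\geq4,\qquad\pi(H)=\prod_{\beta\in\Sigma_0^+}\beta(H),\qquad\underline H=\min_{\beta\in\Sigma_0^+}\beta(H).$$
The Cartan projection $\kappa:G\to\overline{\fa^+}$ defines a length function $|g|=|\kappa(g)|$, and $|\kappa(zgz')-\kappa(g)|\le|z|+|z'|$. We set $B_R=\{g:|g|\le R\}$ and $B=B_1$.

A bi-$K$-invariant function $\phi$ is called \emph{radial}, and is also viewed as a function on $\fa^+$. We normalize Haar measure so that $\int_G\phi=\int_{\fa^+}\phi J$, where $J=\prod_{\beta>0}(2\sinh\beta)^{m_\beta}$. The spherical functions $\varphi_\theta$, $\theta\in\fa$, are positive definite and dominated by $\Xi=\varphi_0$. We have $\Xi(g^{-1})=\Xi(g)$, $\Xi(bgb')\asymp\Xi(g)$ for $b,b'\in B$, and $\Xi(e^H)\le C(1+|H|)^ne^{-\rho(H)}$ (see \cite{An}). Since $\int_K\Xi(hkg)\,dk=\Xi(h)\Xi(g)$, it follows that
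\begin{equation}\label{XiXi}
\int_{B_R}\Xi(h)\Xi(hg)\,dh\le CR^{2d}\,\Xi(g)\qquad(R\geq1).
\end{equation}

The spherical transform is $\widetilde\phi(\theta)=\int_G\phi\,\varphi_{-\theta}$, and convolution by $\phi$ on $L^2(G)$ has norm $\sup|\widetilde\phi|$. The Plancherel density $|\mathbf c(\theta)|^{-2}$ is comparable to $\pi(\theta)^2$ near $0$ and is at most $C\pi(\theta)^2(1+|\theta|)^C$. If $\Delta$ is the Laplacian of $G/K$ and $D=\Delta+|\rho|^2$, then $\widetilde{D\phi}=-|\theta|^2\widetilde\phi$, and on $\fa^+$
\begin{equation}\label{radial}
J^{1/2}D\phi=(\Delta_\fa+V_0)(J^{1/2}\phi).
\end{equation}
Here $V_0$ and each of its derivatives are $O(e^{-\underline H})$ for $\underline H\geq1$.

We shall compare $\varphi_\theta$ with
$$\cE_\theta(H)=\frac{c_W}{\pi(i\theta)\pi(H)}\sum_{w\in W}\det(w)\,e^{i\langle w\theta,H\rangle},$$
where $c_W$ is chosen so that $\cE_\theta(0)=1$. By Harish-Chandra's formula \cite{HC} for a compact group with positive roots $\Sigma_0^+$, this function is entire in $(\theta,H)$. For real $\theta$ it is the Fourier transform of a $W$-invariant probability measure on the ball of radius $|\theta|$ in $\fa$.

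\begin{lemma}\label{asym}
There is $c_0>0$ such that, for $\theta\in\fa$ and $\underline H\geq1$,
$$J(H)^{1/2}\varphi_\theta(e^H)=c_0\,\pi(H)\big(\cE_\theta(H)+O(|\theta|+1/\underline H)\big).$$
\end{lemma}

\begin{proof}
Since $|\varphi_\theta|\le\varphi_0$, it is enough to treat small $\theta$. Harish-Chandra's expansion and the product formula for $\mathbf c$ \cite[IV.5--6]{He} write the left side as
$$\pi(i\theta)^{-1}\sum_w\det(w)\,b_H(w\theta)\,e^{i\langle w\theta,H\rangle}.$$
The functions $b_H$ are holomorphic and uniformly bounded on a fixed neighbourhood of $0$, and $b_H(0)$ is a positive constant up to $O(e^{-\underline H})$. After a smooth cutoff, $b_H(\theta)=\int\check b_H(Y)e^{i\langle\theta,Y\rangle}dY$ for small real $\theta$, with $\check b_H$ bounded in the Schwartz space. The left side thus equals
$$c_W^{-1}\int\check b_H(Y)\,\pi(H+Y)\,\cE_\theta(H+Y)\,dY.$$
Now use $|\pi(H+Y)/\pi(H)-1|\le C(1+|Y|)^n/\underline H$ and $|\nabla\cE_\theta|\le|\theta|$.
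\end{proof}

\begin{definition}
Let $N$ be a large parameter. A \emph{shell} is a set $\cA=\{g:\kappa(g)\in N\cC\}$, where $\cC\subset\fa^+$ is compact and independent of $N$. Constants may depend on $\cC$. For a function $V$ with compact support in $\fa^+$ we put
$$V^{[N]}(g)=N^{-r}\,V(\kappa(g)/N)\,e^{-2\rho(\kappa(g))}.$$
We also put $\omega=N^{-2d}\,\Xi$.
\end{definition}

The inverse of a shell is a shell. On a shell, Lemma \ref{asym} gives
\begin{equation}\label{Xishell}
\Xi=c_0\,\pi(\kappa)e^{-\rho(\kappa)}(1+O(1/N)),\qquad\omega\,\Xi\asymp N^{-r}e^{-2\rho(\kappa)}.
\end{equation}

\begin{lemma}\label{add}
Let $g$ range over a shell, and let $1\le R=o(N)$.

1) For $z,z'\in B_R$ we have $\Xi(zgz')\Xi(g)=\Xi(zg)\Xi(gz')(1+O(R/N))$ and $\int_K\Xi(zkg)^2dk=\Xi(g)^2(1+O(R/N))$.

2) If $V$ is Lipschitz and $\phi\in L^1(G)$ is radial and supported in $B_R$, then
$$(V^{[N]}*\phi)(g)=\frac{e^{-2\rho(\kappa(g))}}{N^r}\Big(\int_G\phi(h)\,V\Big(\frac{\kappa(g)-\kappa(h)}N\Big)dh+O\Big(\|\phi\|_1\frac{\log N}N\Big)\Big).$$
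\end{lemma}

\begin{proof}
We may assume $g=e^H$. Write $z\in Ke^{I'(z)}u^+$ and $z'\in u^-e^{I(z')}K$, with $u^\pm$ in the positive and negative unipotent subgroups. All these factors have length $O(R)$, while $e^Hu^-e^{-H}$ and $e^{-H}u^+e^H$ are within $e^{-cN}$ of the identity. Moving the latter two elements to the ends of the product, we get
\begin{equation}\label{kadd}
\kappa(ze^Hz')=H+I'(z)+I(z')+O(e^{-cN}).
\end{equation}
Recall that $\int_Ke^{-2\rho(I(kz'))}dk=1$ and $\int_Ke^{-\rho(I(kz'))}dk=\Xi(z')$. So 1) follows from \eqref{Xishell} and \eqref{kadd}, after passing to inverses for the second formula.

For 2), let $Y\in\overline{\fa^+}$ with $|Y|\le R$, and give $I=I(ke^{-Y})$ its law under the probability measure $e^{-2\rho(I)}dk$. By Kostant's convexity theorem, $Y+I$ lies in the cone spanned by the positive roots, so $|Y+I|\le C\rho(Y+I)$. Moreover
$$\E\,e^{\rho(Y+I)}=e^{\rho(Y)}\Xi(e^Y)\le CN^n.$$
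Jensen's inequality gives $\E|Y+I|\le C\log N$. Insert this and \eqref{kadd} in $\int_G\phi(h)V^{[N]}(gh^{-1})\,dh$, with $Y=\kappa(h)$.
\end{proof}

\subsection{On lattices}

Let $\Gamma$ be a lattice in $G$, and put $m(z)=|\{\gamma\in\Gamma:|z^{-1}\gamma z|\le2\}|$. This function is left $\Gamma$-invariant, and it is bounded if $\Gamma$ is uniform. Counting overlaps gives, for $\phi\geq0$ and $z,z'\in G$,
\begin{equation}\label{count}
\sum_{\gamma\in\Gamma}\int_B\phi(bz^{-1}\gamma z')\,db\le m(z)\int_G\phi,\qquad\sum_{\gamma\in\Gamma}\int_B\phi(z^{-1}\gamma b)\,db\le m(e)\int_G\phi.
\end{equation}
For a function $\phi$ on $G$, define $\phi_z$ on $\Gamma$ by $\phi_z(\gamma)=\phi(z^{-1}\gamma)$, and set $\phi^\sharp(g)=\sup_{b,b'\in B}|\phi(bgb')|$.

\begin{lemma}\label{sample}
Let $\phi$ be radial, bounded and compactly supported. Then
$$\|\,|\phi_z|\,\|\le Cm(z)^{1/2}\int_G\phi^\sharp\,\Xi.$$
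If $\phi$ is smooth, then also $\|\phi_z\|\le Cm(z)^{1/2}\sup_\theta(1+|\theta|)^C|\widetilde\phi(\theta)|$.
\end{lemma}

\begin{proof}
Suppose first that $\phi=\chi*\phi'*\chi'$, with $\chi,\chi'$ fixed, bounded and supported in $B$. The matrix $[\phi((\gamma z)^{-1}\gamma')]$ has norm $\|\phi_z\|$. It factors through the operator with kernel $\phi'(s^{-1}t)$ on $L^2(G)$, by means of the maps $\delta_\gamma\mapsto\chi((\gamma z)^{-1}\,\cdot\,)$ and $\delta_{\gamma'}\mapsto\chi'((\,\cdot\,)^{-1}\gamma')$ from $\ell^2(\Gamma)$ to $L^2(G)$. These have norms at most $Cm(z)^{1/2}$ and $C$. Hence $\|\phi_z\|\le Cm(z)^{1/2}\sup|\widetilde{\phi'}|$.

The first claim follows, because $|\phi|\le C\,1_B*\phi^\sharp*1_B$. For the second, take $2k>\dim G/K$. A parametrix for $\Delta^k$ gives continuous radial $\chi_0,\chi_1$, supported in $B$, with $\phi=\Delta^k\phi*\chi_0+\phi*\chi_1$ for all $\phi$. Apply this on both sides of $\phi$.
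\end{proof}

In particular, by \eqref{XiXi} and \eqref{count}, for a function $y$ on $\Gamma$ supported in a ball of radius $O(N)$,
\begin{equation}\label{dom}
|y|\le\omega\quad\Longrightarrow\quad\|y\|\le C\quad\text{and}\quad\sum_\Gamma|y|\,\Xi\le C.
\end{equation}

The next lemma is all we need to know about cusps.

\begin{lemma}\label{cusp}
There are left $\Gamma$-invariant Borel sets $G_N\subset G$ such that $m\le e^{C(\log N)^2}$ on $G_N$ and
$$\vol(\Gamma\backslash(G\setminus G_N))=O(N^{-\infty}),\qquad\int_{\Gamma\backslash G_N}m\le C(\log N)^{2r}.$$
\end{lemma}

\begin{proof}
If $\Gamma$ is uniform, take $G_N=G$. Otherwise $\Gamma$ is arithmetic modulo the centre \cite{Mar}, and $\Gamma\backslash G$ is covered by finitely many translated Siegel sets $g_0U_0\exp(\mathfrak c)K_0$ \cite[\S\S12--13]{Bo}. Here $K_0$ is compact, $\mathfrak c$ is a translate of a cone of dimension at most $r$, and $\bigcup_{H\in\mathfrak c}e^{-H}U_0e^H$ is relatively compact. The part of a Siegel set where $|H|>T$ has measure $O(e^{-cT})$.

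Let $G_N$ be the $\Gamma$-saturation of the parts where $|H|\le T=(\log N)^2$. It is covered by $O(T^r)$ sets $\Gamma z_0B$ with $|z_0|=O(T)$. On such a set $m\le e^{CT}$, and $m(z)\le\sum_\gamma1_{z_0B_3}(\gamma z)$. The last function has integral $\vol(B_3)$ over $\Gamma\backslash G$.
\end{proof}

\section{Parseval's formula and spectral synthesis}

In this section we only use that $|\cdot|$ is a proper length function on $\Gamma$. Put $\ell=1+|\cdot|$. We show that Theorem \ref{main} follows from a suitable failure of Parseval's formula.

\begin{proposition}\label{crit}
Let $c\in(0,1]$ and $C,s>0$. Let $f\in A(\Gamma)$ satisfy $\ell^{-s}f\in\ell^2(\Gamma)$. Let $x_j$ be functions supported in $\{\ell\le C2^j\}$, and put $x=\sum_jx_j$. Assume that
\begin{itemize}
\item[i)] for every $p$, we have $\|x_j\|_p\le2^{-cj}$ and $\|x_j\|\le2^{Cj}$ for all large $j$;
\item[ii)] $\sum_\Gamma\ell^c|xf|<\infty$;
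\item[iii)] $\sum_j\langle x_j,f\rangle$ converges to a number different from $\sum_\Gamma xf$.
\end{itemize}
Then there are $x'\in C_r^*(\Gamma)$ and $f'\in A(\Gamma)$ with $x'f'=0$ and $\langle x',f'\rangle\neq0$.
\end{proposition}

We need two lemmas. The first turns an $L^p$ bound into a bound in operator norm.

\begin{lemma}\label{trunc}
Given $c,s>0$, there are $p$ and $C$ with the following property. Let $T\geq2$, and let $x$ be supported in $\{\ell\le T\}$, with $\|x\|_p\le T^{-2c}$ and $\|x\|_q\le T\sqrt q$ for all $q$. Then there is $y\in\ell^1(\Gamma)$ with $\|y\|\le CT^{-c}$ and $\|\ell^s(x-y)\|_2\le CT^{-s}$.
\end{lemma}

\begin{proof}
Composing a Taylor polynomial of $\arcsin$ with $\sin$, we get an odd trigonometric polynomial $\Pi$ with $|\Pi(t)-t|\le C|t|^{p/2}$ on $\R$. For an operator with polar decomposition $u|x|$, put $\Pi(x)=u\,\Pi(|x|)$. This is a power series in the convolution products $x*x^**\cdots*x$ of odd degree $i$, with coefficients at most $C^i/i!$.

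Let $y=T^{-c}\,\Pi(T^cx)$. Then $y\in\ell^1(\Gamma)$, $\|y\|\le CT^{-c}$ and $\|x-y\|_2\le CT^{-cp/2}$. The term of degree $i$ is supported in $\{\ell\le iT\}$. Its $\ell^2$ norm is at most $(CT^{1+c}\sqrt{2i})^i/i!$, which is at most $2^{-i}$ once $i\geq i_0=C'T^{2+2c}$. Hence
$$\|\ell^s(x-y)\|_2\le C(i_0T)^sT^{-cp/2}+\sum_{i>i_0}(iT)^s2^{-i},$$
and it suffices to take $p$ large.
\end{proof}

\begin{lemma}\label{round}
Let $f$ and $c$ be as in Proposition \ref{crit}, and let $\varepsilon>0$ be small. If $x\in C_r^*(\Gamma)$ satisfies $\sum_\Gamma\ell^c|xf|\le\varepsilon$, then there are $x'\in C_r^*(\Gamma)$ and $f'\in A(\Gamma)$ with $x'f'=0$ and
\begin{equation}\label{close}
\|x'-x\|+\|f'-f\|_2\le C\varepsilon^{c/16}.
\end{equation}
The constants depend only on $c$, $s$ and an upper bound for $\|\ell^{-s}f\|_2$.
\end{lemma}

\begin{proof}
It suffices to find $x',f'$ satisfying \eqref{close}, $|f'|\le|f|$ and $\sum\ell^c|x'f'|\le\varepsilon/2$. We can then iterate and pass to the limit.

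Form a random subset $E$ of $\{xf\neq0\}$ by selecting the points $g$ independently, with probabilities $p_g=\min(1,|x(g)/f(g)|)$. Put $f'=f(1-1_E)$. Put $z(g)=x(g)(1_E(g)/p_g-1)$ if $x(g)f(g)\neq0$, and $z(g)=0$ otherwise. Then $(x+z)f'=0$ and $\E z=0$. Both $\E|z|^2$ and $\E|f-f'|^2$ are pointwise at most $|xf|$.

Consider the norm $\|y\|_{\rm sg}=\sup_qq^{-1/2}\|y\|_q$. By Lemma \ref{moments} and the inequality $\sup_qt_q\le2+2\sum_q(t_q/2)^q$, random signs $s_g$ satisfy $\E\|\sum s_gy(g)\lambda(g)\|_{\rm sg}\le C\|y\|_2$. Let $z_j$ be the restriction of $z$ to $\{2^j\le\ell<2^{j+1}\}$. Symmetrization gives $\E\|z_j\|_{\rm sg}\le C\varepsilon^{1/2}2^{-cj/2}$. So we can fix $E$ such that
$$\|f-f'\|_2\le C\varepsilon^{1/2},\qquad\|z_j\|_{\rm sg}\le C\varepsilon^{1/2}2^{-cj/4}\quad(j\geq0).$$

For small $\varepsilon$, Lemma \ref{trunc} applies to $z_j$ with $T=2^{j+1}/\varepsilon$ and with $c/16$, $s+2$ in place of $c$, $s$. Let $y_j$ be the resulting elements and $x'=x+\sum y_j$. Then \eqref{close} holds, and $x'f'=\sum_j(y_j-z_j)f'$. The Cauchy--Schwarz inequality gives $\sum\ell^c|x'f'|\le C\varepsilon^2\le\varepsilon/2$.
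\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
For large $j$, apply Lemma \ref{trunc} to $x_j$ with $T=2^{(C+1)j}$, and call the result $y_j$. Put $y_j=x_j$ for the other $j$. We obtain $\sum_j\|y_j\|<\infty$ and $\sum_j\sum_\Gamma\ell\,|(x_j-y_j)f|<\infty$. So $y=\sum y_j$ lies in $C_r^*(\Gamma)$, and $\sum\ell^c|yf|<\infty$. Since $y_j\in\ell^1(\Gamma)$, we have $\langle y_j,f\rangle=\sum_\Gamma y_jf$. Therefore
$$\langle y,f\rangle-\sum_\Gamma yf=\sum_j\langle x_j,f\rangle-\sum_\Gamma xf=:\mathcal D\neq0.$$

Delete the coefficients of $y$ on a large finite set. This gives $y'$ with $\sum\ell^c|y'f|\le\varepsilon$, and it does not change $\mathcal D$, so $|\langle y',f\rangle-\mathcal D|\le\varepsilon$. Lemma \ref{round}, applied to $y'$, gives $x',f'$ with $x'f'=0$ and
$$|\langle x',f'\rangle-\langle y',f\rangle|\le\|x'-y'\|\,\|f'\|_A+\|y\|_2\,\|f'-f\|_2.$$
The right side tends to $0$ with $\varepsilon$.
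\end{proof}

\section{Spherical functions near a wall}

This section contains the estimate that distinguishes higher rank from rank one. We first construct a compactly supported substitute for $\Xi$.

Let $h\geq0$ be the Euclidean Fourier transform of a smooth rotation invariant function supported in the unit ball of $\fa$, with $h(0)>0$. For $S\geq1$, let $\nu_S$ be the probability measure proportional to $h(S\theta)|\mathbf c(\theta)|^{-2}d\theta$, and put
$$\sff=\int\varphi_\theta\,d\nu_S(\theta),\qquad\Psi=\int\cE_{S\theta}\,d\nu_S(\theta).$$
The function $\sff$ is real and positive definite, with $\sff(e)=1$ and $|\sff|\le\Xi$. By the Paley--Wiener theorem \cite[IV.7]{He} it is supported in $B_S$. Hence $\|\sff\|_{L^2(G)}\le CS^d$, and $\sff=(\lambda_G(\cdot)\zeta_0,\zeta_0)$ for a unit vector $\zeta_0\in L^2(G)$.

All moments of $S\theta$ under $\nu_S$ are bounded independently of $S$. So $\Psi$ is a real $W$-invariant function whose derivatives are bounded independently of $S$, and $\Psi\geq1/2$ on a fixed ball $\{|H|\le c_1\}$, where $c_1\le1$. By Lemma \ref{asym},
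\begin{equation}\label{fasym}
J^{1/2}\sff=c_0\,\pi(H)\big(\Psi(H/S)+O(1/S+1/\underline H)\big).
\end{equation}

Let $\alpha$ be a simple root, and write $H=t+s\alpha/|\alpha|$ with $t\perp\alpha$. Choose $\chi\in C_c^\infty(\alpha^\perp)$ of integral $1$, supported where $|t|<c_1/2$ and all roots in $\Sigma_0^+\setminus\{\alpha\}$ are positive. Choose $\vartheta\in C_c^\infty(1,2)$ with $\int\vartheta=0$ and $\int s\,\vartheta(s)\,ds=1$. Both functions are taken real. For small $\varepsilon>0$ put
$$u_\varepsilon(H)=\chi(t)\,\varepsilon^{-1}\vartheta(s/\varepsilon).$$
Integration against $u_\varepsilon$ measures $\varepsilon$ times a derivative in the direction of $\alpha$. On the functions $\cE_\theta/\Psi$ it is much smaller, uniformly in $\theta$.

\begin{lemma}\label{wall}
We have $\big|\int_\fa u_\varepsilon\,\cE_\theta/\Psi\big|\le C\varepsilon^2$ for all $\theta\in\fa$ and $S\geq1$.
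\end{lemma}

\begin{proof}
The integral is an entire function $\mathcal I$ of $\theta$. Antisymmetrizing in $s$, we find
$$\pi(i\zeta)\,\mathcal I(\zeta)=\frac{c_W}2\sum_w\det(w)\,\widehat U(w\zeta),\qquad U(H)=\frac{\chi(t)\,\varepsilon^{-1}\vartheta(|s|/\varepsilon)}{\pi(H)\Psi(H)},$$
where $\widehat U(\zeta)=\int U(H)e^{i\langle\zeta,H\rangle}dH$. The odd function $\vartheta(|s|)/s$ has vanishing moments of orders $0$, $1$ and $2$. It therefore equals $\vartheta_1'''$ for some $\vartheta_1\in C_c^\infty(\R)$, and
$$U(H)=\varepsilon^2\,\frac{\chi(t)\,s}{\pi(H)\Psi(H)}\ \partial_s^3\big(\varepsilon^{-1}\vartheta_1(s/\varepsilon)\big).$$
The fraction is smooth near $s=0$, with bounded derivatives. Write $\zeta=\zeta'+\zeta_\alpha\alpha/|\alpha|$. Integration by parts in $s$ and in $t$ gives
$$|\widehat U(\zeta)|\le C\varepsilon^2\Big(\frac{1+|\zeta_\alpha|}{1+|\zeta'|}\Big)^3\qquad(|\operatorname{Im}\zeta|\le1).$$

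If a root $\beta$ is not orthogonal to $\alpha$, then $1+|\zeta_\alpha|\le C(1+|\beta(\zeta)|)(1+|\zeta'|)$. The root system is irreducible of rank at least two, so $\Sigma_0^+$ contains three such roots: $\alpha$, an adjacent simple root, and the reflection of the latter in $\alpha^\perp$. Consequently
$$|\pi(\zeta)\,\mathcal I(\zeta)|\le C\varepsilon^2\prod_{\beta\in\Sigma_0^+}(1+|\beta(\zeta)|)\qquad(|\operatorname{Im}\zeta|\le1).$$

Fix a regular unit vector $H_0$. Given $\theta\in\fa$, choose $r_0\in(0,1]$ at distance at least $1/(4n)$ from the $n$ numbers $|\beta(\theta)/\beta(H_0)|$. On the circle $\zeta=\theta+zH_0$, $|z|=r_0$, all $|\beta(\zeta)|$ are bounded below, so $|\mathcal I(\zeta)|\le C\varepsilon^2$ there. The maximum principle finishes the proof.
\end{proof}

Assume now that $S\geq\varepsilon^{-5}$. Put $u=S^{-r}u_\varepsilon(\cdot/S)$, and define a smooth radial function supported in $B_S$ by
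$$\sx_\alpha=\frac{u}{c_0\,\pi\,\Psi(\cdot/S)\,J^{1/2}}.$$

\begin{proposition}\label{test}
With constants independent of $\varepsilon$ and $S$, we have
\begin{itemize}
\item[1)] $\sx_\alpha\sff J=u\,(1+O(1/(\varepsilon S)))$;
\item[2)] $\int_G\sx_\alpha^\sharp\,\Xi\le C$ and $\|\sx_\alpha\|_{L^2(G)}\le C\varepsilon^{-3/2}S^{-d}$;
\item[3)] $\|(\sx_\alpha)_z\|\le C\varepsilon^2m(z)^{1/2}$ and $\|\,|(\sx_\alpha)_z|\,\|\le Cm(z)^{1/2}$ for all $z\in G$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $M=\varepsilon S$. We have $|u|\le C\varepsilon^{-1}S^{-r}$. The 2-neighbourhood of the support of $u$ has measure $O(\varepsilon S^r)$, and on it $\underline H\asymp M$ and $J^{1/2}\Xi\asymp\pi\asymp\varepsilon S^n$. This gives 2), and 1) follows from \eqref{fasym}.

By Lemmas \ref{asym} and \ref{wall},
$$|\widetilde\sx_\alpha(\theta)|\le C(\varepsilon^2+|\theta|+1/M).$$
Each differentiation of $J^{1/2}\sx_\alpha$ gains a factor $1/M$, so \eqref{radial} gives
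$$|\theta|^{2k}|\widetilde\sx_\alpha(\theta)|\le\int_G|D^k\sx_\alpha|\,\Xi\le C_kM^{-2k}.$$
Use the first bound for $|\theta|\le M^{-1/2}$ and the second otherwise. As $M^{-1/2}\le\varepsilon^2$, we get $|\widetilde\sx_\alpha(\theta)|\le C_k\varepsilon^2(1+|\theta|)^{-k}$ for all $k$. Now 3) follows from Lemma \ref{sample}.
\end{proof}

\section{Factorization of radial measures}

From now on $\eta=N^{-a}$, where $a\in(0,1/100)$ is a small constant. Only finitely many powers of $\eta^{-1}$ will occur, with exponents independent of $a$. We take $a$ so small that all of them are at most $N^{1/100}$.

\begin{definition}
We write $\beta\lesssim\beta'$ if $\beta\le C_\epsilon N^\epsilon\beta'$ for every $\epsilon>0$. Let $y$ be a random function on $\Gamma$, supported in a shell. We write $\tn y\tn\lesssim\beta$ if $\tn y\tn_p\lesssim\beta$ for every $p$. We write $y\prec y_0$ if, for every $p$, $\|y(g)\|_{L^p(\Prob)}\lesssim y_0(g)$ uniformly in $g$.
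\end{definition}

By Lemma \ref{moments} and \eqref{dom}, $y\prec\beta\omega$ implies $\tn y\tn\lesssim\beta$.

We use the scales $N_j=2^j$ for $j\geq j_0$, with $j_0$ large, and put $\eta_j=N_j^{-a}$. Fix a nonzero $Q\in C_c^\infty(\fa^+)$ with $Q\geq0$, and let $\mu_j$ be the restriction of $Q^{[N_j]}$ to $\Gamma$.

\begin{lemma}\label{mass}
We have $\liminf_j\sum_\Gamma\mu_j>0$.
\end{lemma}

\begin{proof}
Take a nonzero continuous $Q_1\geq0$ with compact support in $\{Q>0\}$, and let $\phi(z)=\sum_\gamma1_B(\gamma z)$. For large $j$,
$$C\sum_\Gamma\mu_j\geq\sum_\gamma\iint_{B\times B}Q_1^{[N_j]}(b^{-1}\gamma b')\,db\,db'=\int_GQ_1^{[N_j]}(g)\int_{\Gamma\backslash G}\phi(z)\phi(zg)\,dz\,dg.$$
By the Howe--Moore theorem \cite{HM}, the inner integral has a positive limit as $g\to\infty$. Moreover $\int_GQ_1^{[N_j]}\to\int_\fa Q_1$.
\end{proof}

The function $Q-2^{-r}Q(\cdot/2)$ has integral zero, so it is the divergence of a smooth vector field with compact support in $\fa^+$. The simple roots form a basis of $\fa$. Hence
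\begin{equation}\label{div}
Q-2^{-r}Q(\cdot/2)=-\sum_{\alpha\text{ simple}}\partial_\alpha V_\alpha,\qquad V_\alpha\in C_c^\infty(\fa^+),
\end{equation}
where $\partial_\alpha$ is the derivative along $\alpha/|\alpha|$. Fix a compact set $\cC\subset\fa^+$ whose interior contains the supports of $Q$, $Q(\cdot/2)$ and the $V_\alpha$. Let $\cA_j$ be the corresponding shell at scale $N_j$.

\begin{proposition}\label{fact}
There are jointly Gaussian, centred, real random functions $X_j,F_j$ on $\Gamma$, supported in $\cA_j$, with the following properties at scale $N=N_j$.
\begin{itemize}
\item[1)] $X_j\prec\eta^{-55-14d}\,\omega$ and $F_j\prec\eta^{1+14d}\,\Xi$.
\item[2)] $\tn X_j\tn\lesssim\eta$ and $\E\|F_j\|_A^2\le C\eta^2$.
\item[3)] Let $F=\sum_kF_k$, and define $Y_j$ by
$$X_jF=\mu_j-\mu_{j+1}+Y_j\,\Xi.$$
Then $\tn\chi Y_j\tn\lesssim\eta^{14}$, uniformly over nonrandom functions $\chi$ with $|\chi|\le1$.
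\end{itemize}
\end{proposition}

\begin{proof}
Apply Section 4 with $S=\eta^{14}N$ and $\varepsilon=\eta^{16}$. Put $v_\alpha=V_\alpha^{[N]}1_{G_N}$. Take independent white noises $W_{j,\alpha}$ on $G$, and define
\begin{align*}
X_j&=\eta^{-31}\sum_\alpha\int_G|v_\alpha(z)|^{1/2}\,(\sx_\alpha)_z\ W_{j,\alpha}(dz),\\
F_j&=\eta\sum_\alpha\int_G\operatorname{sgn}(v_\alpha(z))\,|v_\alpha(z)|^{1/2}\,\sff_z\ W_{j,\alpha}(dz).
\end{align*}
They are supported in $\cA_j$, since $S=o(N)$.

The variances of the two integrals at a point are the values of $|v_\alpha|*\sx_\alpha^2$ and $|v_\alpha|*\sff^2$. By Lemma \ref{add} and \eqref{Xishell}, these are at most $CN^{-2d}\,\Xi^2$ times $\varepsilon^{-3}S^{-2d}$ and $S^{2d}$ respectively. This proves 1).

By \eqref{count}, $\sum_\gamma|V_\alpha^{[N]}(\gamma z)|\le C$ for all $z$. So Lemma \ref{cusp} gives
\begin{equation}\label{vm}
\int_G|v_\alpha|\,m\lesssim1,\qquad\int_G|V_\alpha^{[N]}-v_\alpha|=O(N^{-\infty}).
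\end{equation}
Lemma \ref{moments} and Proposition \ref{test} now give $\tn X_j\tn\lesssim\eta^{-31}\varepsilon^2=\eta$. Next, $\sff_z(\gamma)=(\lambda_G(\gamma)\zeta_0,\lambda_G(z)\zeta_0)$. Thus $F_j=(\lambda_G(\cdot)\zeta_0,\zeta_1)$ for a random vector $\zeta_1$ with $\E\|\zeta_1\|^2\le C\eta^2$. The restriction of $\lambda_G$ to $\Gamma$ is a multiple of $\lambda$, so 2) follows.

To prove 3), we treat the fluctuation and the mean of $X_jF$ separately. Let $(X',F')$ be an independent copy of $(X_j,F)$. The pairs $(X^\pm,F^\pm)=(X_j\pm X',F\pm F')/\sqrt2$ are again independent copies, and
$$X_jF-X'F'=X^+F^-+X^-F^+.$$
By Jensen's inequality, $\tn\chi(X_jF-\E X_jF)/\Xi\tn_p\le2\,\tn\chi X_jF'/\Xi\tn_p$. Only boundedly many $\cA_k$ meet $\cA_j$, so $F'/\Xi\prec\eta^{1+14d}$ on $\cA_j$. By the first part of Lemma \ref{moments} and Proposition \ref{test},
$$\tn\chi\,(\sx_\alpha)_zF'/\Xi\tn\lesssim\eta^{1+14d}\,m(z)^{1/2}\qquad(v_\alpha(z)\neq0).$$
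The second part of that lemma and \eqref{vm} give $\tn\chi X_jF'/\Xi\tn\lesssim\eta^{14d-30}\le\eta^{14}$.

The mean is $\E X_jF=\eta^{-30}\sum_\alpha v_\alpha*(\sx_\alpha\sff)$. Replacing $v_\alpha$ by $V_\alpha^{[N]}$ changes it by a function $y\,\Xi$ with $|y|\le C\eta^{-30}\omega$, by Lemma \ref{add}. By \eqref{count} and Proposition \ref{test}, $\sum_\gamma|\sx_\alpha\sff|(z^{-1}\gamma)\le C$ for all $z$. So $\sum_\Gamma|y|\,\Xi=O(N^{-\infty})$ by \eqref{vm}. It follows that $\|y\|_2=O(N^{-\infty})$, and then $\|\chi y\|_p=O(N^{-\infty})$ by \eqref{holder} and \eqref{dom}.

Finally, $\varepsilon S/N=\eta^{30}$. Taylor's formula and the moment conditions on $\vartheta$ give
$$\int_\fa u(H')\,V_\alpha(H-H'/N)\,dH'=-\eta^{30}\big(\partial_\alpha V_\alpha(H)+O(S/N)\big).$$
Combining this with Lemma \ref{add}, Proposition \ref{test} and \eqref{div}, we obtain on $\Gamma\cap\cA_j$
$$\eta^{-30}\sum_\alpha V_\alpha^{[N]}*(\sx_\alpha\sff)=\mu_j-\mu_{j+1}+O(\eta^{14})\,\omega\,\Xi.$$
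The last term is handled by \eqref{dom}.
\end{proof}

\section{Multiplication by Gaussian fields}

We now attach two Gaussian vectors to each $g\in G$. Roughly speaking, one depends on the beginning of a geodesic from $e$ to $g$, and the other on its end. Multiplying a Fourier series by a function of the two vectors will act on norms like tensoring with an integral operator.

Let $R=N^{1/2}$, and let $\nu$ be the normalized Haar measure on $B_R$. Let $\be_g\in L^2(\nu)$ be the positive unit vector proportional to $z\mapsto\Xi(z^{-1}g)$. On a shell, Lemma \ref{add} gives
\begin{equation}\label{eg}
\be_g(z)=\frac{\Xi(z^{-1}g)}{\Xi(g)}\,\big(1+O(N^{-1/2})\big).
\end{equation}
Let $L=\lceil\eta^{-1}\rceil$, and let $W_i,W_i'$ ($1\le i\le L$) be independent white noises on $(B_R,\nu)$. Put
$$\xi(g)=(W_i(\be_g))_i,\qquad\xi'(g)=(W_i'(\be_{g^{-1}}))_i,\qquad Z(g)=L^{-1/2}\,\xi(g)\cdot\xi'(g).$$
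For each $g$, the vectors $\xi(g)$ and $\xi'(g)$ are independent and standard Gaussian. In this section $d\zeta$ denotes the standard Gaussian measure on $\R^L$.

\begin{definition}
For a bounded function $\psi$ on $\R$, put
$$\Theta_\psi(\zeta_1,\zeta_2)=\int\psi(L^{-1/2}\zeta_1\cdot\zeta)\,\overline{\psi(L^{-1/2}\zeta_2\cdot\zeta)}\,d\zeta,\qquad\|\psi\|_*=\Big(\iint|\Theta_\psi|^2\Big)^{1/4}.$$
\end{definition}

Thus $\|\psi\|_*$ is the Schatten 4-norm of the operator with kernel $\psi(L^{-1/2}\zeta_1\cdot\zeta)$. It can be far smaller than $\|\psi\|_\infty$.

\begin{proposition}\label{label}
Let $y$ be a random function on $\Gamma$, supported in a shell and independent of the $W_i,W_i'$. Assume that $y\prec N^{1/100}\omega$ and $\tn y\tn\lesssim\beta$. If $|\psi|,|\psi'|\le\Lambda$, then
$$\tn\psi(Z)\,y\tn\lesssim\|\psi\|_*\,\beta+\Lambda N^{-1/10}.$$
The implied constants depend on $y$ and $\psi$ only through those in the hypotheses.
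\end{proposition}

The proof rests on two lemmas. Fix a shell $\cA$. For $g,h\in\Gamma$, put $p_g(h)=\omega(h)\omega(hg)/\omega(g)$ if $h,hg\in\cA$, and $p_g(h)=0$ otherwise.

\begin{lemma}\label{geom}
There is a set $\cB\subset\Gamma\cap\cA$ with $\|\omega1_\cB\|_2=O(N^{-\infty})$ such that, for all $g\in\Gamma$,
$$\sum_hp_g(h)\,\|\be_h-\be_{hg}\|\le CN^{-1/4},\qquad\Big\|\sum_{h\notin\cB}p_g(h)\,\be_h\Big\|\le CN^{-1/4}.$$
\end{lemma}

\begin{proof}
By \eqref{XiXi}, \eqref{count} and \eqref{eg},
\begin{equation}\label{pg}
\sum_hp_g(h)\le C,\qquad\sum_hp_g(h)\,\be_h(z)\be_{hg}(z)\le Cm(z).
\end{equation}

Let $\nu'$ and $\be'_h$ be defined with $R+1$ in place of $R$. Positive unit vectors satisfy
$$\tfrac12\|\be_h-\be_{hg}\|^2\le1-(\be_h,\be_{hg})^2=\min_{t\in\R}\|\be_h-t\be_{hg}\|^2.$$
For $b\in B$ we have $bB_R\subset B_{R+1}$, and $\vol(B_{R+1})\le C\vol(B_R)$. Substituting $bz$ for $z$ in the last norm and using \eqref{eg}, we get
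$$\|\be_h-\be_{hg}\|^2\le C\big(1-(\be'_{bh},\be'_{bhg})\big)\qquad(h,hg\in\cA).$$
Let $\chi=\chi_0(\kappa/N)$, where $\chi_0\in C_c^\infty(\fa^+)$ is nonnegative and $\chi=1$ on $B\cA$. By \eqref{count},
$$\sum_hp_g(h)\|\be_h-\be_{hg}\|^2\le\frac C{N^{2d}\,\Xi(g)}\int_G\chi(h)\chi(hg)\,\Xi(h)\Xi(hg)\big(1-(\be'_h,\be'_{hg})\big)dh.$$
Up to an error $O(N^{-1/2})\,\Xi(h)\Xi(hg)$, we may replace $\Xi(h)\Xi(hg)(\be'_h,\be'_{hg})$ by $\int\Xi(z^{-1}h)\Xi(z^{-1}hg)\,d\nu'(z)$. After substituting $zh$ for $h$ in this term, the integral becomes
$$\iint\big(\chi(h)\chi(hg)-\chi(zh)\chi(zhg)\big)\,\Xi(h)\Xi(hg)\,dh\,d\nu'(z).$$
The bracket is $O(R/N)$, and it vanishes unless $|h|\le CN$. By \eqref{XiXi}, $\sum_hp_g(h)\|\be_h-\be_{hg}\|^2\le CN^{-1/2}$. The first estimate follows by the Cauchy--Schwarz inequality.

Let $\cB$ be the set of $h\in\Gamma\cap\cA$ with $\|\be_h1_{G\setminus G_N}\|>1/N$. By \eqref{eg} and \eqref{count}, $\sum_{h\in\Gamma\cap\cA}\omega(h)^2\be_h(z)^2\le C$ for all $z\in B_R$. Also by \eqref{count}, each orbit $\Gamma z$ has at most $C\vol(B_R)$ points in $B_R$. Hence $\nu(G\setminus G_N)=O(N^{-\infty})$, and $\|\omega1_\cB\|_2=O(N^{-\infty})$.

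Put $\phi=\sum_hp_g(h)\min(\be_h,\be_{hg})$. In view of the first estimate and the definition of $\cB$, it remains to bound $\|\phi1_{G_N}\|$. By \eqref{pg}, $\phi^2\le Cm$, so $\phi\le e^{C(\log N)^2}$ on $G_N$. On the other hand $\int\Xi(z^{-1}h)\,d\nu(z)=\Xi(h)\int\Xi\,d\nu$, so
$$\int\phi\,d\nu\le C\int\Xi\,d\nu\le CR^d\vol(B_R)^{-1/2}\le Ce^{-cR}.$$
Therefore $\|\phi1_{G_N}\|=O(N^{-\infty})$.
\end{proof}

\begin{lemma}\label{oneside}
For $\zeta\in\R^L$, let $y_\zeta$ be a nonrandom function supported in $\Gamma\cap\cA$, with $|y_\zeta|\le\omega$ and $|y_{\zeta_1}-y_{\zeta_2}|\le|\zeta_1-\zeta_2|\,\omega$. Put $y(h)=y_{\xi(h)}(h)$. Let $y'_\zeta$ and $y'$ be of the same kind. Then, for every $q$,
$$\tn\,y^**y'-\textstyle\int y_\zeta^**y'_\zeta\,d\zeta\,\tn_q\le C_q\,L^{1/2}N^{-1/4}.$$
\end{lemma}

\begin{proof}
By \eqref{holder} and \eqref{dom}, we may assume that all $y_\zeta$ vanish on $\cB$. We have
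$$(y^**y')(g)=\sum_h\overline{y_{\xi(h)}(h)}\ y'_{\xi(hg)}(hg).$$
Replace $\xi(hg)$ by $\xi(h)$. By Lemma \ref{geom}, this changes the sum by at most $C_qL^{1/2}N^{-1/4}\omega(g)$ in $L^q(\Prob)$. The new sum has mean $\int(y_\zeta^**y'_\zeta)(g)\,d\zeta$.

If the noise $(W_i)$ is shifted by $w\in L^2(\nu;\R^L)$, the new sum changes by at most
$$2\omega(g)\sum_{h\notin\cB}p_g(h)\int|w|\,\be_h\,d\nu\le CN^{-1/4}\omega(g)\,\|w\|,$$
again by Lemma \ref{geom}. By Gaussian concentration for Lipschitz functions, it lies within $C_qN^{-1/4}\omega(g)$ of its mean in $L^q(\Prob)$. Now apply Lemma \ref{moments} and \eqref{dom}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{label}]
We may assume $\Lambda=1$. The part $y''$ of $y$ where $|y|>N^{1/90}\omega$ satisfies $y''\prec N^{-k}\omega$ for all $k$, so we discard it. After conditioning on $y$, we may assume that $y$ is nonrandom and $|y|\le N^{1/90}\omega$.

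Let $\zeta\mapsto\zeta^\circ$ be the nearest point projection onto the ball of radius $2\sqrt L$. The complement of this ball has Gaussian measure at most $e^{-cL}=O(N^{-\infty})$. So we may replace the kernel $\psi(L^{-1/2}\zeta_1\cdot\zeta_2)$ by
$$\mathcal K(\zeta_1,\zeta_2)=\psi(L^{-1/2}\zeta_1^\circ\cdot\zeta_2^\circ),$$
both in $\psi(Z)y$ and in $\Theta_\psi$. This kernel is 2-Lipschitz in each variable.

Put $y_\zeta=\mathcal K(\zeta,\xi')\,y$, and note that $N^{2/90}L^{1/2}N^{-1/4}\le CN^{-1/5}$. Lemma \ref{oneside}, applied conditionally on $\xi'$, gives
$$\tn\mathcal K(\xi,\xi')\,y\tn_{2q}^2\le\tn\textstyle\int y_\zeta^**y_\zeta\,d\zeta\tn_q+C_qN^{-1/5}.$$
By the trace property and H\"older's inequality, with indices taken modulo $q$,
$$\Big\|\int y_\zeta^**y_\zeta\,d\zeta\Big\|_q^q\le\int\prod_{i=1}^q\|y_{\zeta_i}*y_{\zeta_{i+1}}^*\|_q\ d\zeta_1\cdots d\zeta_q\le\Big(\iint\|y_{\zeta_1}*y_{\zeta_2}^*\|_q^2\Big)^{q/2}.$$
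The second step bounds the trace of the $q$-th power of a kernel by the $q$-th power of its Hilbert--Schmidt norm. Finally, apply Lemma \ref{oneside} to the adjoints $y_{\zeta_1}^*$ and $y_{\zeta_2}^*$, with the noises $W'_i$ and the shell $\cA^{-1}$. This gives
$$\tn y_{\zeta_1}*y_{\zeta_2}^*\tn_q\le|\Theta_\psi(\zeta_1,\zeta_2)|\,\|y\|_{2q}^2+C_qN^{-1/5}.$$
Combining the three estimates by Minkowski's inequality, we get
$$\tn\mathcal K(\xi,\xi')\,y\tn_{2q}^2\le\|\psi\|_*^2\,\|y\|_{2q}^2+C_qN^{-1/5}.\qedhere$$
\end{proof}

We will use the proposition for approximations of the Dirac measure.

\begin{lemma}\label{delta}
Let $0<\tau\le L^{-1/2}$ and $\delta(s)=\tau^{-1}e^{-s^2/2\tau^2}$. For large $L$ and all $u\in\R$,
$$\|\delta\|_*\le C,\quad\|\delta-1\|_*\le CL^{-1/2},\quad\|\delta'\|_*\le CL^{-1/4},\quad\|e^{iu\,\cdot}\|_*\le C(1+|u|)^{-4}.$$
Moreover, $Z(g)$ is symmetric, its density is at most $C$, and $\E\,Z(g)\delta'(Z(g))\to-1$ as $L\to\infty$.
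\end{lemma}

\begin{proof}
Let $\Sigma=L^{-1}[\zeta_i\cdot\zeta_k]_{i,k\le2}+\tau^2\,\mathrm{Id}$. Gaussian integration gives
\begin{gather*}
\Theta_\delta=(\det\Sigma)^{-1/2},\qquad\Theta_{\delta'}=\Sigma_{12}(\det\Sigma)^{-3/2},\\
\Theta_{\delta-1}=(\det\Sigma)^{-1/2}-\Sigma_{11}^{-1/2}-\Sigma_{22}^{-1/2}+1.
\end{gather*}
The last expression vanishes to second order at $\Sigma=\mathrm{Id}$. Now $\Sigma-\mathrm{Id}$ is $O(L^{-1/2})$ in every $L^p$. Also, $L^2\det\Sigma$ dominates a product of independent chi-square variables with $L$ and $L-1$ degrees of freedom. So each fixed negative moment of $\det\Sigma$ is bounded for large $L$, and the same holds for $\Sigma_{ii}$. The first three bounds follow. For the fourth,
$$\|e^{iu\,\cdot}\|_*^4=\iint e^{-u^2|\zeta_1-\zeta_2|^2/L}=(1+4u^2/L)^{-L/2}\le(1+u^2/4)^{-8}\qquad(L\geq16).$$

Given $\xi'(g)$, the variable $Z(g)$ is centred Gaussian with variance $v=|\xi'(g)|^2/L$, and $Z(g)\delta'(Z(g))$ has conditional mean $-v(v+\tau^2)^{-3/2}$. This gives the last assertions.
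\end{proof}

Finally, $\Xi Z$ is locally close to a function of moderate norm in $A(\Gamma)$.

\begin{lemma}\label{Phi}
Let $t$ be smooth and supported in the interior of a compact set $\cC'\subset\fa^+$. There is a random function $\Phi$ on $\Gamma$, determined by the $W_i,W_i'$ and supported in the shell of $\cC'$, such that $\E\|\Phi\|_A^2\le CL$ and
$$\Phi=\Xi\,\big(t(\kappa/N)\,Z+\mathsf r\big),\qquad\E|\mathsf r(g)|^2\le C/N.$$
\end{lemma}

\begin{proof}
Let $\phi$ be the radial function $c_0J^{-1/2}\pi\,t(\cdot/N)$. By \eqref{radial}, we have $\|(1-N^2D)^k\phi\|_{L^2(G)}\le C_kN^d$. For large $k$, the function $(1+N^2|\theta|^2)^{-k}$ has norm $O(N^{-d})$ in $L^2$ of the Plancherel measure. By the Cauchy--Schwarz inequality, $\int|\widetilde\phi|\,|\mathbf c|^{-2}\le C$. So $\phi$ is a coefficient of $\lambda_G$ with vectors of bounded norm. Put
$$\Phi(g)=L^{-1/2}\sum_{i=1}^L\iint\phi(z^{-1}gz')\,W_i(dz)\,W_i'(dz').$$
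Each summand is a coefficient of $\lambda_G$ with two independent random vectors of bounded second moment. Hence $\E\|\Phi\|_A^2\le CL$. By \eqref{Xishell}, \eqref{eg} and Lemma \ref{add},
$$\phi(z^{-1}gz')=\Xi(g)\,\be_g(z)\,\be_{g^{-1}}(z')\,\big(t(\kappa(g)/N)+O(N^{-1/2})\big)$$
on the shell, which gives the bound for $\mathsf r$.
\end{proof}

\section{Nonexistence of summation processes}

We can now construct the data required by Proposition \ref{crit}.

\begin{proof}[Proof of Theorem \ref{main}]
Keep the notation of Proposition \ref{fact}. Choose $t$ and $\cC'$ as in Lemma \ref{Phi}, with $0\le t\le1$ and $t=1$ on $\cC$. Put $t_k=t(\kappa/N_k)$, and let $\chi_k$ be the indicator function of $\{\kappa\in N_k\cC'\}$. Let $I_j$ be the set of $k\geq j_0$ with $\chi_k\chi_j\neq0$. On $I_j$, the number $|k-j|$ is bounded by a constant independent of $j$ and $a$.

For each $k\geq j_0$, take $Z_k$, $\Phi_k$ and $\mathsf r_k$ from Section 6 at scale $N_k$. We choose the noises for different $k$ independent of each other and of all $X_j,F_j$. Let $\delta_k$ be the function of Lemma \ref{delta} with $\tau_k=\eta_k^{56+14d}$. Put
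$$b_k=\eta_k^{5/8},\qquad b=\sum_kb_kt_k,\qquad P=\frac F{b\,\Xi}.$$
Here $b\geq b_j$ on $\cA_j$, and we set $P=0$ outside $\bigcup_j\cA_j$. Define
\begin{align}
f&=F+\sum_kb_k\Phi_k=\Xi\sum_kb_k\big(t_k(Z_k+P)+\mathsf r_k\big),\label{fdef}\\
X_j'&=X_j\prod_{k\in I_j}\delta_k(Z_k+\chi_kP),\qquad T_j=\frac{\mu_j}{b\,\Xi}\sum_k\chi_k\,\delta_k'(Z_k),\nonumber\\
x_j&=X_j'-T_j+T_{j+1}.\nonumber
\end{align}
Thus $X_j'$ is concentrated where $f$ nearly vanishes. The function $x_j$ is supported in $\cA_j$, and $x=\sum_jx_j=\sum_jX_j'-T_{j_0}$ pointwise.

We have $\E\|F_k+b_k\Phi_k\|_A^2\le C\eta_k^{1/4}$ and $\E|f|^2\le C\,\Xi^2$. So almost surely $f\in A(\Gamma)$ and $\ell^{-d-1}f\in\ell^2(\Gamma)$. We now check the three conditions of Proposition \ref{crit}. Below, $N=N_j$ and $\eta=\eta_j$.

\medskip
\emph{Condition i).} On $\cA_j$, Proposition \ref{fact} and $d\geq4$ give
$$X_jP=\frac{\mu_j-\mu_{j+1}}{b\,\Xi}+\frac{Y_j}b,\qquad X_jP\prec\eta^{-55}\omega,\qquad X_jP^2\prec\eta^{14d-53-5/4}\omega\le\eta\,\omega.$$
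Since $\mu_j,\mu_{j+1}\le C\omega\,\Xi$, we also get $Y_j/b\prec\eta^{-55}\omega$ and
$$\tn\chi_kY_j/b\tn\lesssim\eta^{13},\qquad\tn\chi_kX_jP\tn\lesssim\eta^{-5/8}.$$
Expand $X_j'$ to first order in $P$, with remainder $\mathcal R_j$. With all indices in $I_j$, this gives
\begin{align*}
x_j={}&X_j\prod_k\delta_k(Z_k)+\sum_k\delta_k'(Z_k)\,\frac{\chi_kY_j}b\\
&+\sum_k\delta_k'(Z_k)\Big(\prod_{l\neq k}\delta_l(Z_l)-1\Big)\chi_kX_jP+\mathcal R_j.
\end{align*}

By independence, Proposition \ref{label} can be applied to one factor after another. Its error terms add up to at most $N^{-1/10}$ times a fixed power of $\eta^{-1}$, hence to at most $\eta$. By Lemma \ref{delta}, the first two terms therefore satisfy $\tn\cdot\tn\lesssim\eta$. In the third term, the bracket is a sum of products each containing a factor $\delta_l(Z_l)-1$. So this term satisfies
$$\tn\cdot\tn\lesssim\eta^{1/4}\,\eta^{1/2}\,\eta^{-5/8}=\eta^{1/8}.$$

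For the remainder, Fourier inversion gives
$$\mathcal R_j=\int_{\R^{I_j}}\prod_k\frac{e^{-\tau_k^2u_k^2/2}\,e^{iu_kZ_k}}{\sqrt{2\pi}}\ y_u\,du,$$
where $y_u=X_j(e^{is_uP}-1-is_uP)$ and $s_u=\sum_ku_k\chi_k$. The function $y_u$ is independent of the $Z_k$, and $|u|^{-2}y_u\prec\eta\,\omega$ uniformly in $u$. Proposition \ref{label} and Lemma \ref{delta} yield
$$\tn\mathcal R_j\tn\lesssim\int|u|^2\Big(\eta\prod_k(1+|u_k|)^{-4}+(1+|u|)N^{-1/10}\Big)\prod_ke^{-\tau_k^2u_k^2/2}\,du\lesssim\eta.$$
Altogether,
\begin{equation}\label{xj}
\tn x_j\tn\lesssim\eta_j^{1/8}.
\end{equation}

By the Borel--Cantelli lemma, almost surely, for every $p$ we have $\|x_j\|_p\le\eta_j^{1/10}$ for large $j$. The set $\Gamma\cap\cA_j$ has at most $e^{CN}$ points, so Gaussian tail bounds give $|X_j|\le N\omega$ for large $j$, almost surely. Then $\|x_j\|\le N^C$ by \eqref{dom}. Thus i) holds almost surely with $c=a/10$.

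\medskip
\emph{Condition ii).} Fix $g$ and condition on all $X_i,F_i$. The variables $Z_k(g)$ are independent, with bounded densities. So for every $s\in\R$,
$$\E\,\delta_k(Z_k(g)+s)\le C,\qquad\E\,|Z_k(g)+s|\,\delta_k(Z_k(g)+s)\le C\tau_k.$$
Since $\chi_k=1$ where $t_k\neq0$, formula \eqref{fdef} gives
$$\E|X_j'f|\le C\big(\tau_j+\tau_j^{-|I_j|}N^{-1/2}\big)\,\Xi\ \E|X_j|\lesssim\eta\,\omega\,\Xi.$$
By \eqref{dom},
\begin{equation}\label{overlap}
\E\sum_\Gamma|X_j'f|\lesssim\eta_j.
\end{equation}
Hence ii) holds almost surely with $c=a/10$.

\medskip
\emph{Condition iii).} On $\cA_j$, the function $f$ agrees with $f_j=\sum_{k\in I_j}(F_k+b_k\Phi_k)$. We have $\E\|f_j\|_A^2\le C$ and $\E\|f_j\|_2^2\le CN^{2d}$. By \eqref{holder} and \eqref{xj}, $\E|\langle x_j,f\rangle|\lesssim\eta^{1/8}N^{2d/p}$ for every $p$. Taking $p$ large, we see that $\sum_j\langle x_j,f\rangle$ converges almost surely and in $L^1(\Prob)$. Now
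$$\sum_{j<i}\langle x_j,f\rangle-\sum_\Gamma xf=\langle T_i,f\rangle-\sum_{j\geq i}\sum_\Gamma X_j'f.$$
By \eqref{overlap}, the random variable $\mathcal D=\sum_j\langle x_j,f\rangle-\sum_\Gamma xf$ therefore satisfies $\E\mathcal D=\lim_i\E\langle T_i,f\rangle$.

By symmetry, $\E\,\delta_k'(Z_k(g))=0$. Using independence, \eqref{fdef} and Lemma \ref{delta}, we get, uniformly on $\Gamma$ as $i\to\infty$,
$$\E(T_if)=\frac{\mu_i}b\sum_{k\in I_i}b_k\Big(t_k\,\E\big(Z_k\delta_k'(Z_k)\big)+O(\tau_k^{-2}N_k^{-1/2})\Big)=-(1+o(1))\,\mu_i.$$
Lemma \ref{mass} shows that $\E\mathcal D<0$. So iii) holds with positive probability.

\medskip
Some realization thus satisfies all the hypotheses of Proposition \ref{crit}, and the theorem follows after rescaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
If $G$ has real rank one, then $\Gamma$ is weakly amenable \cite{CH}. That is, there are finitely supported functions which tend pointwise to $1$ and are bounded in the completely bounded multiplier norm. They form an approximate unit for $A(\Gamma)$, which gives 6). This norm does not depend on the cocycle \cite[Proposition 4.3]{BC}, which gives 2). The implications 2) $\Rightarrow$ 3) $\Rightarrow$ 4) $\Rightarrow$ 5) are clear.

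If the rank is at least two, take $x$ and $f$ from Theorem \ref{main}. The normal functional $f$ vanishes on the span in 5) but not on $x$, so 5) fails. Further, $\langle x,f\varphi\rangle=0$ for finitely supported $\varphi$, hence for all $\varphi\in A(\Gamma)$. So $f\notin\overline{fA(\Gamma)}$, and 6) fails.
\end{proof}

\begin{remark}
1) The conclusion of Theorem \ref{main} passes to every discrete group containing $\Gamma$, by extending $x$ and $f$ by zero. Similarly, $(\Gamma,\sigma)$ has no Fourier summing net if $\sigma$ is a coboundary on some subgroup of finite index: apply the theorem to that subgroup.

2) Uniform lattices in $SL(3,\R)$ have the rapid decay property \cite{La1}, hence polynomial H-growth in the sense of \cite{BC}. So polynomial H-growth alone does not produce a summation process.

3) No rearrangement of the Fourier series of $x$ has a norm convergent subsequence of partial sums. For hyperbolic groups and groups of polynomial growth, such a rearrangement always exists \cite{MV}.

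4) Our method does not decide whether $C_r^*(\Gamma)$ has Grothendieck's approximation property when $\Gamma$ is uniform. Nor does it treat cocycles that remain nontrivial on all subgroups of finite index.
\end{remark}

\end{document}
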